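# Bipartite Perfect Matching and Maximum Flow on Planar Graphs in Polynomial Time and $n^\varepsilon$ Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bipartite perfect matching, maximum flow, and negative cycle detection on planar graphs held in read-only memory. For every constant $\varepsilon>0$ we give deterministic polynomial-time algorithms that use $O(n^\varepsilon)$ bits of working space, when weights and capacities are polynomially bounded integers. The best previous space bound for these problems in polynomial time was $O(n^{1/2+\varepsilon})$.

## 1 Introduction

Many graph problems can be solved either in polynomial time or in very little space, but no known algorithm does both. Directed reachability is the standard example. Savitch's algorithm [16] needs only $O(\log^2 n)$ space but takes superpolynomial time, while the best space bound in polynomial time is $n/2^{\Theta(\sqrt{\log n})}$, due to Barnes et al. [3]. Wigderson [19] asked whether $O(n^{1-\varepsilon})$ is possible. This question led to a line of work on planar graphs, which includes reachability in about $\sqrt n$ space [10, 2], with smaller bounds for grids [11] and layered planar graphs [6].

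This paper concerns matchings and flows in planar graphs. Under planar duality these become problems about negative cycles, even when the input has no weights. We show that they can be solved in polynomial time with an arbitrarily small polynomial amount of space.

All our algorithms are deterministic. The input is read-only, the output is write-only, and space is the number of bits of working memory. The number of vertices is $n$.

### 1.1 Perfect Matching

Given a bipartite graph, the *perfect matching problem* is to find a set of edges that covers each vertex exactly once. If there is none, then the graph has a *Hall violator*, that is, a subset of one side with fewer neighbors than members. The planar case includes tiling a region with holes by dominoes.

Miller and Naor [13] reduced the planar case to shortest paths with negative weights in the dual graph. The problem is in nondeterministic logarithmic space (see Datta et al. [7]), so Savitch's algorithm decides it in $O(\log^2 n)$ space and $n^{O(\log n)}$ time. Chakraborty and Tewari [5] obtained polynomial time and $O(n^{1/2+\varepsilon})$ space. As far as we know, no exponent below $1/2$ has been achieved. We prove that every positive exponent is possible.

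**Theorem 1.** *Let $\varepsilon>0$ be a constant. Given a bipartite planar graph, we can find a perfect matching or a Hall violator in polynomial time and $O(n^\varepsilon)$ space.*

The exponent $1/2$ is a natural limit for algorithms that store a value at each vertex of a separator, since planar separators may need $\Omega(\sqrt n)$ vertices.

### 1.2 Maximum Flow and Negative Cycles

For directed flows we obtain the following bound.

**Theorem 2.** *Let $\varepsilon>0$ be a constant. Given a planar digraph with polynomially bounded integer capacities and a total of $t$ sources and sinks, we can find a maximum flow and a minimum cut in polynomial time and $O(n^\varepsilon+t\log n)$ space.*

The terminals may lie anywhere in the graph. For one source and one sink the space is $O(n^\varepsilon)$, whereas combining [13] and [5] gives $O(n^{1/2+\varepsilon})$.

Both theorems rest on an algorithm for weights of either sign. A *potential* assigns a number $\pi(v)$ to each vertex. It is *feasible* for edge weights $w$ if $\pi(v)\le \pi(u)+w(u,v)$ for every edge $(u,v)$. A feasible potential exists exactly when there is no negative cycle.

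**Theorem 3.** *Let $\varepsilon>0$ be a constant. Given a planar digraph with integer weights of polynomially bounded absolute value, we can find a negative cycle or a feasible integer potential in polynomial time and $O(n^\varepsilon)$ space. In the second case, distances and shortest paths can be found within the same bounds.*

Here too the previous bound was $O(n^{1/2+\varepsilon})$ [5]. The degree of our running times grows quickly with $1/\varepsilon$. The results do not cover non-bipartite, minimum-weight, or maximum-cardinality matching.

### 1.3 Techniques

We start from an idea that Bille, Fagerberg, and Gørtz [4] used to search Ziv-Lempel compressed text. A tree whose parent pointers can be read need not be stored. It is enough to select a few nodes, keep information only there, and recover the rest by walking towards the root. We use this directly to find separators in small space. We then apply it to forests of short directed paths, selecting nodes so that their paths to the roots cut the graph into manageable parts. The selection is repeated a constant number of times, and each time the number of paths drops by a polynomial factor.

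Negative weights add a difficulty. A long path can have weight close to zero, so rounding errors cannot be charged to its weight. We therefore give each edge a positive *size* in addition to its signed *cost*. The forests are built from the sizes, and costs are approximated up to a small fraction of the size. We then show that a constant number of rounds of such approximations yields an exact feasible potential. This last reduction does not use planarity.

Several ingredients have earlier origins. Contracting clusters before computing a separator is from Frederickson [8] and Imai et al. [10]. Separating by directed paths, and remembering only a few earliest entry points on each, is from Thorup [18]. Jain and Tewari [11] use a related device in small space, and Stolee and Vinodchandran [17] use forests with few roots. Our scaling follows Goldberg [9]. Lemma 4 adapts to signed costs the smoothing of approximate distances that Rozhoň et al. [15] developed for nonnegative weights.

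## 2 Planar Graphs in Small Space

A *walk* in a digraph follows the edge directions, and a *path* is a walk without repeated vertices. A single vertex is a *trivial* path. For a function $a$ on the edges, $a(Q)$ is its sum along the walk $Q$, and $d_a(u,v)$ is the resulting distance. The part of a path $Q$ from $x$ to $y$ is $Q[x,y]$. *Components* always refer to the underlying undirected graph. A vertex counts as its own ancestor and descendant.

Fix $q=\lceil 13/\varepsilon\rceil$ and $k=\lceil n^{1/q}\rceil$. The values $n$ and $k$ stay the same when we pass to subgraphs. Constants may depend on $q$ and on the degree of the polynomial that bounds the weights. We assume that $n$ is large enough for $k$ to exceed any such constant.

A procedure is *light* if it takes $n^{O(1)}$ time and $O(k^{13})=O(n^\varepsilon)$ space. Its output may be much larger than its space. We use the following standard fact throughout.

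**Proposition 1.** *A constant number of light procedures, each reading the input and the outputs of the earlier ones, together form a light procedure.*

*Proof.* Intermediate outputs are not stored. When a procedure needs a bit of an earlier output, we rerun the earlier procedure until that bit appears. The space bounds add and the time bounds multiply. ∎

Undirected connectivity can be decided in logarithmic space [14], and a planar embedding can be found in logarithmic space [1, 14]. So can a spanning tree extending a given forest: list the forest edges first, and keep an edge when its ends are not connected by earlier edges. Parents, ancestors, and subtree sums in a rooted tree also reduce to connectivity.

We need one result of Lipton and Tarjan [12]. Given a planar graph with $m$ nonnegatively weighted vertices and $0<\delta\le1$, one can find in $O(m\log m)$ time a set of $O(\sqrt{m/\delta})$ vertices whose removal leaves no component with more than a $\delta$ fraction of the weight.

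### 2.1 Selecting Separator Vertices

**Lemma 1.** *Let $H$ be a planar graph with $m=O(n)$ vertices and maximum degree at most 3. A light procedure finds a set $Y$ of $O(m/k^2)$ vertices such that each component of $H-Y$ has at most $k^5$ vertices.*

*Proof.* Consider a component with $s>k^5$ vertices. Take a rooted spanning tree and let $\tau=\lceil s/k^5\rceil$. Scan the vertices by decreasing depth. Select a vertex if at least $\tau$ of its descendants do not yet have a selected ancestor, and select the root at the end.

Assign each vertex to its nearest selected ancestor. This gives connected clusters of fewer than $3\tau$ vertices, and all but one have at least $\tau$ vertices. We store only the at most $k^5+1$ selected vertices, and find the cluster of any other vertex by following parents.

Contracting the clusters and dropping loops and parallel edges gives a planar graph that fits in memory. Weight each cluster by its number of vertices and apply the Lipton-Tarjan result with $\delta=1/k$. This removes $O(k^3)$ clusters, hence $O(k^3\tau)=O(s/k^2)$ vertices, and leaves components of at most $s/k$ vertices.

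Doing this once to every component with more than $k^5$ vertices is a light procedure that removes $O(m/k^2)$ vertices. After $q$ repetitions no such component remains. ∎

### 2.2 Selecting Paths in a Forest

The next bound depends on the number of trees in a forest, and not on how large they are.

**Lemma 2.** *Let $G$ be an undirected planar graph with at most $n$ vertices, and let $F$ be a spanning forest of $p$ rooted trees. A light procedure finds a vertex set $S$ such that*

1. *$|S|=O(p/k^2)$, and*
2. *after all ancestors of vertices in $S$ are deleted from $G$, each component contains at most $3k^5$ roots.*

*Proof.* If $p\le k^5$, return the empty set. Otherwise make $G$ simple, add edges to make it connected, and embed it. Place a new vertex in each face, join it to every vertex occurrence on the boundary walk, and attach it to $F$ as a leaf using one of these edges. Every face is now a triangle. It suffices to treat this larger graph, since a new vertex in $S$ can afterwards be replaced by its parent.

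Let $\Gamma$ be the graph whose nodes are the triangles and whose edges are dual to the edges outside $F$. It is planar and has maximum degree at most 3. Extend $F$ to a spanning tree by adding $p-1$ edges. The edges outside this tree are dual to a spanning tree $T^*$ of the dual graph. Thus $\Gamma$ consists of $T^*$ and $p-1$ extra edges.

Mark the ends of the extra edges, and mark one triangle at each root of $F$. Take the minimal subtree of $T^*$ that contains the at most $3p$ marked nodes, suppress its unmarked nodes of degree two, and put back the extra edges. The result $H$ is planar, has maximum degree at most 3, and has at most $6p$ nodes.

Let $Y$ be the set given by Lemma 1 for $H$. Marked nodes that are connected in $\Gamma-Y$ are also connected in $H-Y$, because a simple path between them cannot enter a discarded branch of $T^*$. Hence each component of $\Gamma-Y$ has at most $k^5$ marked nodes. Let $S$ be the set of corners of the triangles in $Y$. This gives property 1.

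Let $X$ be the set of ancestors of $S$. We claim that for $v\notin X$, all triangles at $v$ lie in one component of $\Gamma-Y$. None of them is in $Y$, since $v\notin S$. We use induction from the leaves of $F$. Two consecutive triangles around $v$ share an edge at $v$.

- If this edge is outside $F$, the triangles are adjacent in $\Gamma$.
- If it leads to a child $v'$, then $v'\notin X$. Both triangles are at $v'$, so they are connected by induction.

Only the edge to the parent remains. A cyclic sequence stays connected when one link is omitted, so the claim holds.

Adjacent vertices share a triangle. Therefore all triangles at a given component of $G-X$ lie in one component of $\Gamma-Y$. Each root has a marked triangle, and a triangle has three corners, so property 2 follows. ∎

## 3 Approximate Distances with Signed Costs

Let $G$ be a planar digraph in which each edge $e$ has an integer *size* $\ell(e)\ge1$ and an integer *cost* $c(e)$, with $|c(e)|\le\ell(e)\le n^{O(1)}$. Negative cycles are allowed. This section proves the following.

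**Lemma 3.** *A light procedure outputs a set $\mathcal W$ of walks with the following property. For every path $Q$, some walk in $\mathcal W$ has the same start and end as $Q$ and has cost at most $c(Q)+\ell(Q)/k^3$.*

### 3.1 Descriptions

We approximate sizes and costs together. Say that $\mathcal W$ *covers* a path $Q$ *with error* $\beta$ if, for each $a\in\{c,\ell\}$, it contains a walk $W$ with the same start and end as $Q$ such that
$$a(W)\le a(Q)+\beta\,\ell(Q).$$
The walks for $c$ and $\ell$ may differ. Initially $\mathcal W$ consists of all trivial paths and all edges, and $\beta=0$. Walks are never removed.

The algorithm has a *phase* for each $\Delta=1,k,k^2,\ldots$, ending with the first value that is at least $n\max_e\ell(e)$. Each phase has $q+1$ *rounds*. The *description* after $i$ rounds consists of $\mathcal W$ and a set $\mathcal P$ of vertex-disjoint paths, called *spines*. It satisfies three conditions.

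- **(a)** Every path of size at most $\Delta/k$ is covered with error $\beta$.
- **(b)** There are at most $n/k^i$ spines, each of size at most $2i\Delta$.
- **(c)** Every path of size at most $\Delta$ with no internal vertex on a spine is covered with error $\beta$.

At the start of a phase we make each vertex a trivial spine, so (b) and (c) hold. Condition (a) holds in the first phase because it concerns only trivial paths. After $q+1$ rounds, (b) shows that there are no spines. Then (c) gives (a) for the next phase.

It remains to show how a round turns description $i$ into description $i+1$. A round will increase $\beta$ by $k^{-4}$. There are $O(1)$ rounds in all, so $\beta\le k^{-3}$ throughout. If $\mathcal P$ is already empty, the round does nothing.

### 3.2 Computing the Spines

Let $X$ be the set of vertices on the spines. For a vertex $v$, consider all prefixes ending at $v$ of walks in $\mathcal W$ that start in $X$. Let $\lambda(v)$ be their minimum size, or $\infty$ if there are none, and put
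$$U=\{v:\lambda(v)\le2\Delta\}.$$
The trivial walks show that $X\subseteq U$.

**Proposition 2.** *If a path of size at most $\Delta$ starts in $X$, then all its vertices are in $U$.*

*Proof.* Let $v\notin X$ be on the path, and let $x$ be the last vertex of $X$ before it. Condition (c) applies to the subpath from $x$ to $v$. Taking $a=\ell$ gives $\lambda(v)\le(1+\beta)\Delta\le2\Delta$. ∎

We define a spanning forest $F$ of $G[U]$. The first vertex of each spine is a root, and every other spine vertex has its predecessor on the spine as parent. For $v\in U\setminus X$, the parent $v'$ is the vertex just before the end of a prefix attaining $\lambda(v)$. Then
$$\lambda(v')+\ell(v',v)\le\lambda(v).$$
Since sizes are positive, following parents from $v$ stays in $U$ and reaches $X$ along edges of total size at most $2\Delta$. Thus $F$ has one tree per spine, and every downward path in $F$ is a directed path of size at most $2(i+1)\Delta$.

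Apply Lemma 2 to $G[U]$ and $F$, ignoring directions, to obtain $S$. For each tree that meets $S$, add the last vertex of its spine to $S$. This at most doubles $|S|$. Let $X'$ be the set of ancestors of the enlarged set.

The forest $F[X']$ has $O(|\mathcal P|/k^2)$ leaves, which is at most $|\mathcal P|/k$. Keep only the edge from each non-leaf to its first child in $X'$. This splits $X'$ into one downward path per leaf. These paths are the new spines, and they satisfy (b).

An old spine is either contained in $X'$ or disjoint from it. In the second case it lies, with its root, in one component of $G[U]-X'$. Hence **each component of $G[U]-X'$ meets at most $3k^5$ old spines**.

### 3.3 Searching for Walks

We now restore (c) for the new spines. First add all subpaths of the old spines to $\mathcal W$. Perform the following for each $a\in\{c,\ell\}$.

Let $B(y,x)$ be the minimum of $a(W)$ over walks $W$ from $y$ to $x$ that are concatenations of four walks of $\mathcal W$, or $\infty$ if there are none. It can be computed by exhaustive search. The walks produced below join $\mathcal W$ only at the end of the round, so they do not affect $B$. For $x\in X$, let $\operatorname{pos}(x)$ be the sum of $a$ along its old spine up to $x$. Set $\eta=\Delta/k^5$.

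For every pair $u,v$ with $B(u,v)$ finite, produce a walk attaining it. In addition, run the following search for every vertex $u$ and every component $C$ of $G[U]-X'$. Start with $R_0=\{u\}$ and $g_0(u)=0$. For $j=1,\ldots,k$:

1. Define, for every vertex $x$,
$$g_j(x)=\min_{y\in R_{j-1}}\bigl(g_{j-1}(y)+B(y,x)\bigr).$$
2. For $x\in X\cap C$ with $g_j(x)$ finite, define its *level* as the integer in $[-k^6,k^6]$ closest to $\lfloor (g_j(x)-\operatorname{pos}(x))/\eta\rfloor$.
3. For each old spine in $C$ and each level that occurs on it, put into $R_j$ the first vertex of the spine with that level. Store with this vertex its value $g_j$ and a minimizing $y$ from step 1.
4. For each $v$ with $g_j(v)$ finite, produce a walk $W$ from $u$ to $v$ with $a(W)=g_j(v)$ by tracing the minimizers.

Values $g_j(x)$ outside $R_j$ are recomputed when needed.

We show that (c) now holds with error $\beta+k^{-4}$. Let $Q$ be a nontrivial path from $u$ to $v$, of size at most $\Delta$ and with no internal vertex in $X'$.

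Put $x_0=u$. Given $x_{j-1}\ne v$, let $x_j$ be the first later vertex of $Q$ that lies in $X$ and satisfies $\ell(Q[x_{j-1},x_j])>\Delta/k$. If there is none, let $x_j=v$. This cuts $Q$ into pieces $Q_j=Q[x_{j-1},x_j]$ for $j=1,\ldots,h$. All but the last have size greater than $\Delta/k$, so
$$h\le k\qquad\text{and}\qquad (h-1)\eta\le\ell(Q)/k^4. \tag{1}$$

Each piece consists of three possibly trivial parts: its longest prefix of size at most $\Delta/k$, at most one further edge, and a remainder with no internal vertex in $X$. By (a) and (c), each part is covered with error $\beta$. Hence
$$B(u,x_1)\le a(Q_1)+\beta\ell(Q_1). \tag{2}$$
If $1\le j<h$ and $y$ is at or before $x_j$ on its old spine, then using the spine as the first of the four walks gives
$$B(y,x_{j+1})\le \operatorname{pos}(x_j)-\operatorname{pos}(y)+a(Q_{j+1})+\beta\ell(Q_{j+1}). \tag{3}$$

If $h=1$, we are done by (2). Otherwise $Q[x_1,x_{h-1}]$ lies in $U$ by Proposition 2. It avoids $X'$ because its vertices are internal to $Q$. So it lies in one component $C$ of $G[U]-X'$. We claim that the search for $u$ and $C$ satisfies
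$$g_j(x_j)\le t_j:=a(Q[u,x_j])+\beta\ell(Q[u,x_j])+(j-1)\eta\qquad(1\le j\le h). \tag{4}$$

For $j=1$ this is (2). Suppose it holds for some $j<h$, and let $z=t_j-\operatorname{pos}(x_j)$. Since $|a(e)|\le\ell(e)$ on every edge, we have $|t_j|\le3\Delta$ and $|\operatorname{pos}(x_j)|\le2i\Delta$. Therefore $|z|<k\Delta=k^6\eta$, and the level of $x_j$ is at most $\lfloor z/\eta\rfloor<k^6$.

The set $R_j$ contains a vertex $y$ with the same level, at or before $x_j$ on the same spine. This level is below $k^6$, so it is at least $\lfloor(g_j(y)-\operatorname{pos}(y))/\eta\rfloor$. It follows that
$$g_j(y)-\operatorname{pos}(y)<z+\eta.$$
Together with (3) this gives
$$g_{j+1}(x_{j+1})\le g_j(y)+B(y,x_{j+1})\le t_j+\eta+a(Q_{j+1})+\beta\ell(Q_{j+1})=t_{j+1},$$
which proves (4).

By (1) and (4), the search produces a walk $W$ from $u$ to $v$ with $a(W)\le a(Q)+(\beta+k^{-4})\ell(Q)$. This establishes (c). Condition (a) persists because no walks are removed.

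### 3.4 Analysis

The forest and the new spines are computed by logarithmic-space operations and one application of Lemma 2. A search stores $k$ sets of at most $3k^5(2k^6+1)$ records each. The searches run one at a time and reuse their space.

A round adds polynomially many walks. Each is a subpath of a spine or a concatenation of at most $4k$ such subpaths and earlier walks. Since there are $O(1)$ rounds, all walks have polynomially many edges and all numbers have $O(\log n)$ bits. A search thus uses $O(k^{12}\log n)=O(k^{13})$ space.

So each round is a light procedure that reads one description and outputs the next. By Proposition 1 the whole algorithm is light, and no description is ever held in memory. After the last phase every path is covered with error at most $k^{-3}$. Lemma 3 follows.

## 4 Negative Cycles

In this section $G$ is a planar digraph with at most one additional edge $(x,y)$. The additional edge is used only to obtain distances at the end.

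For costs and sizes as in Section 3, apply Lemma 3 to the planar part. Let $A'(u,v)$ be the least cost of a walk in $\mathcal W$ from $u$ to $v$. Set $A=A'$ if there is no additional edge, and otherwise set
$$A(u,v)=\min\{A'(u,v),\ A'(u,x)+c(x,y)+A'(y,v)\}.$$
A path uses the additional edge at most once. So if $c$ has no negative cycle, then
$$d_c(u,v)\le A(u,v)\le c(Q)+\ell(Q)/k^3\quad\text{for every path $Q$ from $u$ to $v$}, \tag{5}$$
and $A(u,v)=\infty$ when there is no such path.

We call a collection of rationals *polynomially bounded* if it can be written with a common denominator and numerators of absolute value $n^{O(1)}$.

### 4.1 Computing Potentials

The error in (5) can be large on a long path, whereas feasibility is a condition on single edges. To close this gap we repeatedly add a small multiple of the sizes to the costs. Each addition ensures that only short paths can improve the current potential, and on short paths (5) is accurate.

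**Lemma 4.** *Let $c$ and $\ell$ be polynomially bounded rational functions on the edges of $G$, with $\ell>0$ and $|c|\le\ell$. A light procedure computes a polynomially bounded potential that is feasible for $c+\ell/k$ whenever $c$ has no negative cycle.*

*Proof.* Multiply $c$ and $\ell$ by $k^2$ times their common denominator, and undo this at the end. Then
$$c_j=c+j\ell/k^2$$
is integral, and $|c_j|\le2\ell$ for $0\le j\le k$. Let $A_j$ be the table in (5) for costs $c_j$ and sizes $2\ell$. Put $E_j=(2/k)^j\,n\max_e\ell(e)$, and let $J$ be the first index with $E_J<1$. Then $J=O(1)$, so $J\le k$. We compute
$$\varphi_0(v)=0,\qquad \varphi_j(v)=\min_u\bigl(\varphi_{j-1}(u)+A_j(u,v)\bigr)\quad(1\le j\le J)$$
and return $\varphi_J$. By Lemma 3 and Proposition 1, this procedure is light and its output is polynomially bounded, whether or not there is a negative cycle.

Suppose that $c$ has no negative cycle. Then no $c_j$ has one. We prove by induction that
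$$\varphi_j(v)\le\varphi_j(u)+c_j(Q)+E_j\quad\text{for every path $Q$ from $u$ to $v$}. \tag{6}$$
For $j=0$ this holds because $c(Q)\ge-E_0$. For $j\ge1$, consider the exact counterpart of $\varphi_j$,
$$\psi_j(v)=\min_u\bigl(\varphi_{j-1}(u)+d_{c_j}(u,v)\bigr).$$
This potential is feasible for $c_j$, and $\psi_j\le\varphi_{j-1}$. Fix $v$, and let a path $Q$ from $u$ attain $\psi_j(v)$. By the induction hypothesis,
$$\varphi_{j-1}(u)+c_{j-1}(Q)+\ell(Q)/k^2=\psi_j(v)\le\varphi_{j-1}(v)\le\varphi_{j-1}(u)+c_{j-1}(Q)+E_{j-1}.$$
Hence $\ell(Q)\le k^2E_{j-1}$. The error of $A_j$ on $Q$ is therefore at most $2\ell(Q)/k^3\le E_j$, and (5) gives
$$\psi_j(v)\le\varphi_j(v)\le\psi_j(v)+E_j. \tag{7}$$
Now let $Q'$ be any path from a vertex $u'$ to $v$. Feasibility of $\psi_j$ and (7) give
$$\varphi_j(v)\le\psi_j(u')+c_j(Q')+E_j\le\varphi_j(u')+c_j(Q')+E_j,$$
which is (6).

Both $\varphi_J$ and $\psi_J$ are integral and $E_J<1$, so (7) forces $\varphi_J=\psi_J$. Thus $\varphi_J$ is feasible for $c_J$, and $c_J\le c+\ell/k$. ∎

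### 4.2 Scaling

Let $w$ be the input weights, and suppose for now that they have no negative cycle. We maintain a number $N>0$ and a potential $\pi$ that is feasible for $w+N$. Initially $\pi=0$ and $N=\max(1,\max_e|w(e)|)$.

In a *scaling step* we put
$$c(u,v)=w(u,v)+\pi(u)-\pi(v),\qquad \ell=c+2N.$$
Since $c\ge-N$, we have $\ell>0$ and $|c|\le\ell$. Every cycle has the same weight under $c$ as under $w$. Lemma 4 gives a potential $\varphi$ that is feasible for
$$c+\frac{\ell}{k}=\frac{k+1}{k}\Bigl(c+\frac{2N}{k+1}\Bigr).$$
Consequently $\pi+\frac{k}{k+1}\varphi$ is feasible for $w+\frac{2N}{k+1}$. We take this potential as the new $\pi$, and $2N/(k+1)$ as the new $N$.

After $O(1)$ steps, $N\le1/(n+1)$. It remains to round $\pi$. Consider the $n+1$ shifts $\theta\in\{0,\frac1{n+1},\ldots,\frac n{n+1}\}$. For each vertex $u$, exactly one shift makes the fractional part of $\pi(u)+\theta$ at least $n/(n+1)$. Some shift therefore does this for no vertex, and we find it by trying them all. With this shift, every edge $(u,v)$ satisfies
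$$\lfloor\pi(v)+\theta\rfloor\le\lfloor\pi(u)+\theta+N\rfloor+w(u,v)=\lfloor\pi(u)+\theta\rfloor+w(u,v).$$
So $\lfloor\pi+\theta\rfloor$ is an integer potential that is feasible for $w$.

### 4.3 Analysis

There are $O(1)$ scaling steps, and each keeps the numbers polynomially bounded. The algorithm is therefore light.

On an arbitrary input, we test after every step whether $\pi$ is feasible for $w+N$. A failed test proves that there is a negative cycle, and we stop. If all tests succeed, rounding gives a feasible integer potential, which proves that there is none.

The remaining outputs need polynomially many calls to this procedure, with $O(\log n)$ additional space.

*Distances.* Suppose the planar input has no negative cycle, and let $u\ne v$. Adding an edge $(v,u)$ of weight $-D$ creates one exactly when $d_w(u,v)<D$. Trying all integers $D$ with $|D|\le n\max_e|w(e)|+1$ determines $d_w(u,v)$ or shows that it is infinite.

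*Shortest paths.* Under $w'=nw+1$ all cycles are positive, and every shortest path is also shortest under $w$. To reach $v$, repeatedly follow an edge $(x,y)$ with $d_{w'}(x,v)=w'(x,y)+d_{w'}(y,v)$.

*Negative cycles.* Find the least $i$ for which the first $i$ edges contain a negative cycle. If the $i$th edge is $(u,v)$, output it together with a shortest path from $v$ to $u$ among the first $i-1$ edges.

This proves Theorem 3.

## 5 Matchings and Flows

Let $G$ be a planar digraph with nonnegative capacities $\operatorname{cap}(e)$ and supplies $b(v)$, all polynomially bounded integers. A *$b$-flow* is a function $f$ on the edges with $0\le f\le\operatorname{cap}$ whose net outflow at each vertex $v$ is $b(v)$. A vertex set $S$ is *overloaded* if its total supply $b(S)$ exceeds the capacity of the edges leaving it. An overloaded set rules out a $b$-flow.

### 5.1 Computing Flows from Potentials

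The following reduction is due to Miller and Naor [13]. We include it to verify the space bound.

**Lemma 5.** *If the supplies sum to zero on each component, we can find an integer $b$-flow or an overloaded set in polynomial time and $O(n^\varepsilon)$ space.*

*Proof.* Treat the components separately, testing all of them before producing output. Embed a component and take a spanning tree. Subtree sums of $b$ give an integer function $f_0$, supported on the tree, with net outflow $b$. It may be negative or exceed the capacities.

Let $L(e)$ and $R(e)$ be the faces to the left and right of $e$. The circulations of a connected plane graph are exactly the differences of face potentials. So the functions with net outflow $b$ are exactly those of the form
$$f(e)=f_0(e)+\pi(L(e))-\pi(R(e)).$$

Form a planar digraph on the faces. For each $e$ it has an edge from $R(e)$ to $L(e)$ of weight $\operatorname{cap}(e)-f_0(e)$, and an edge from $L(e)$ to $R(e)$ of weight $f_0(e)$. Then $0\le f\le\operatorname{cap}$ holds exactly when $\pi$ is feasible.

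This digraph can be generated in logarithmic space. A negative loop is already a negative cycle. Otherwise we discard loops, keep the lightest of parallel edges, pad with isolated vertices to $\Theta(n)$ vertices, and apply Theorem 3. A feasible integer potential gives an integer $b$-flow.

Suppose instead that we obtain a simple negative cycle. It cannot consist of the two dual edges of a single $e$, since their weights sum to $\operatorname{cap}(e)\ge0$. It therefore crosses exactly the edges of a cut in $G$, once each. Let $S$ be the set of vertices on its left. An edge leaving $S$ contributes $\operatorname{cap}(e)-f_0(e)$, and an edge entering $S$ contributes $f_0(e)$. The weight of the cycle is thus the capacity leaving $S$ minus $b(S)$, so $S$ is overloaded. We find it by deleting the crossed edges and testing connectivity. ∎

### 5.2 Analysis

Consider a bipartite planar graph with sides $V_1$ and $V_2$. If some component has more vertices on one side than on the other, its larger side is a Hall violator. Otherwise direct every edge from $V_1$ to $V_2$ with capacity $n$, set $b=1$ on $V_1$ and $b=-1$ on $V_2$, and apply Lemma 5.

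An integer $b$-flow is a perfect matching. An overloaded set $S$ has no outgoing edge, since $b(S)\le n$, and it has $|S\cap V_1|>|S\cap V_2|$. Hence $S\cap V_1$ is a Hall violator. This proves Theorem 1.

For maximum flow we store only the supplies of the $t$ terminals, initially zero. All other supplies remain zero. We use Lemma 5 to look for a source and a sink in the same component such that a $b$-flow still exists after adding 1 to the supply of the source and subtracting 1 from that of the sink. We make this change and repeat until no such pair exists.

An integer flow that is not maximum has an augmenting path, whose ends form such a pair. The final $b$-flow is therefore maximum. Each change increases the flow value by one, so there are polynomially many changes. The vertices reachable from the sources in the final residual graph form a minimum cut, and Theorem 3 identifies them. The stored supplies take $O(t\log n)$ bits, which proves Theorem 2.
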